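\documentclass{article}
\title{A central limit theorem for the zeroes of the Hurwitz zeta-function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{Lem}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\E}{\mathbb{E}}

\begin{document}
\maketitle

\begin{abstract}
Let $S(t,\alpha)$ be the error term in the formula that counts the zeroes of the Hurwitz zeta-function $\zeta(s,\alpha)$. It is proved unconditionally that, if $\alpha$ is irrational and not a Liouville number, and $t$ is uniform in $[T,2T]$, then
\[
\frac{\pi\sqrt{2}\,S(t,\alpha)}{\sqrt{\log\log T}}
\]
tends in distribution to a standard normal variable. Thus Selberg's theorem on $S(t)$ holds, with the same constant, for a function that has no Euler product. Theorem \ref{T2} shows that $\arg\zeta(\frac12+it,\alpha)$ is also asymptotically normal, but with twice the variance of $\arg\zeta(\frac12+it)$.
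\end{abstract}

\section{Introduction}

For $0<\alpha\le1$ the Hurwitz zeta-function is the continuation of
\[
\zeta(s,\alpha)=\sum_{n\ge0}(n+\alpha)^{-s},\qquad s=\sigma+it,\quad\sigma>1.
\]
Let $N(T,\alpha)$ count, with multiplicity, its zeroes\footnote{By Spira \cite{Spira} every zero with $t\ge1$ has $-1<\sigma<1+\alpha$, so the choice of strip affects the count by $O(1)$.} in $-2<\sigma<3$, $0<t\le T$, and define $S(T,\alpha)$ by
\[
N(T,\alpha)=\frac{T}{2\pi}\log\frac{T}{2\pi e\alpha}+S(T,\alpha).
\]
The analogue of the Riemann--von Mangoldt formula is the estimate
\[
S(T,\alpha)=O(\log T),
\]
for which see \cite{GS} and \cite{LG}. For $\alpha=1$ the typical size of the error is far smaller. Selberg's work \cite{Selberg} shows that, for $t$ uniform in $[T,2T]$, the quantity $S(t,1)$ is asymptotically normal with variance $(2\pi^2)^{-1}\log\log T$. His method approximates $\log\zeta(s)$ by a sum over primes, and it has been extended to other Euler products; see \cite{BH}. Vassaux \cite{Vassaux} has shown that $\log\zeta(s)$ behaves like a Brownian motion as $s$ approaches the critical line.

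When $\alpha$ is irrational there is no such sum over primes, and there are zeroes even in $\sigma>1$ (Davenport and Heilbronn \cite{DH}, Cassels \cite{Cassels}). Heap and Sahay \cite{HS} have evaluated the fourth moment of $\zeta(\frac12+it,\alpha)$ under a Diophantine condition, and conjecture that the function itself, rather than its logarithm, is Gaussian. Even that conjecture would give information about the argument only modulo $2\pi$. As far as I know, the typical order of $S(t,\alpha)$ has not been determined for any irrational $\alpha$.

The approach taken here is to count the turns that $\zeta(\sigma+it,\alpha)$ makes about the origin as $\sigma$ decreases. Write $\sigma=\frac12\pm e^{-u}$. For most of the range $0<u<\log\log T$ the function, suitably normalised, is shown to imitate a stationary Gaussian process in $u$. The two sides of the critical line give independent processes. The winding of such a process obeys a central limit theorem, and Jensen's formula disposes of what is left of the range.

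The only hypothesis is that $\alpha$ is irrational and not a Liouville number. That is, for some $c,\kappa>0$,
\begin{equation}\label{dio}
\|q\alpha\|\ge cq^{-\kappa}\qquad(q=1,2,\ldots),
\end{equation}
where $\|\cdot\|$ is the distance to the nearest integer. This admits every algebraic irrational, numbers such as $1/\pi$, $1/e$ and $\log2$, and all $\alpha$ outside a set of Hausdorff dimension zero. The main result is

\begin{theorem}\label{T1}
Let $\alpha\in(0,1)$ satisfy \eqref{dio}. For every real $v$,
\[
\lim_{T\to\infty}\frac1T\operatorname{meas}\Big\{t\in[T,2T]:S(t,\alpha)\le v\sqrt{\frac{\log\log T}{2\pi^2}}\Big\}=\frac1{\sqrt{2\pi}}\int_{-\infty}^ve^{-z^2/2}\,dz.
\]
\end{theorem}

In particular, $S(t,\alpha)/\sqrt{\log\log t}$ is unbounded both above and below. The constant agrees with Selberg's, but \S\ref{comp} shows that it arises in a different way.

Some of the ingredients have precedents. The Gaussian process is the analytic function of Peres and Vir\'ag \cite{PV} restricted to a ray; this function is known to be the limit of Dirichlet series with independent coefficients \cite{BDIM}. The central limit theorem for the winding of stationary Gaussian processes is due to Buckley and Feldheim \cite{BF}. The scarcity of multiplicative relations among the shifts of a fixed algebraic number was shown in \cite{BGKS} and \cite{HSW}. For additively twisted sums of a random multiplicative function, Soundararajan and Xu \cite{SX} proved a Gaussian limit, and Benatar, Nishry and Rodgers \cite{BNR} obtained Gaussian moments on average over the twist. Here one needs joint moments of growing order for a fixed $\alpha$, and these are computed in \S\ref{prelim}.

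\section{The ingredients for counting zeroes}

Write $e(z)=e^{2\pi iz}$, and let $F(s,\alpha)$ be the entire function given by $\sum_{m\ge1}e(m\alpha)m^{-s}$ for $\sigma>1$. Put
\[
f_1(s)=\zeta(s,\alpha),\qquad f_2(s)=F(s,\alpha)+e^{\pi is}F(s,-\alpha).
\]
For $t\ge1$ both have polynomial growth in vertical strips. Hurwitz's formula \cite[Thm 12.6]{Apostol} reads
\[
\zeta(1-s,\alpha)=\Gamma(s)(2\pi)^{-s}e^{-\pi is/2}f_2(s).
\]
By Stirling's formula, the factor multiplying $f_2(s)$ has argument $t\log(t/2\pi e)+O(1)$ when $\sigma$ is bounded. On $\sigma=3$, for large $t$, both $\alpha^sf_1(s)$ and $e(-\alpha)f_2(s)$ lie within $\frac14$ of $1$.

Let $\theta_j(t)$ be the change in $\arg f_j$ along the segment from $3+it$ to $\frac12+it$; the countably many ordinates of zeroes are ignored. Apply the argument principle to a rectangle with sides on $\sigma=3$ and $\sigma=-2$, and use $\zeta(1-\bar s,\alpha)=\overline{\zeta(1-s,\alpha)}$ on its left half. This gives
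\begin{equation}\label{split}
S(t,\alpha)=\frac{\theta_1(t)+\theta_2(t)}{2\pi}+O(1).
\end{equation}

Changes of argument will be bounded by the following lemma of Backlund \cite{Backlund}.

\begin{Lem}\label{back}
Let $f$ be holomorphic, with $|f|\le M$, in $|s-s_0|\le R$. If $0<r<R$ and $f$ has no zero on the segment $[s_0-r,s_0]$, then the change in $\arg f$ along this segment is at most
\[
\pi+\pi\,\frac{\log(M/|f(s_0)|)}{\log(R/r)}
\]
in modulus.
\end{Lem}
\begin{proof}
One may suppose that $f(s_0)>0$. The argument changes by at most $\pi$ between consecutive zeroes of $\Re f$. Bound the number of these by applying Jensen's formula to $\frac12\{f(s_0+z)+\overline{f(s_0+\bar z)}\}$.
\end{proof}

From now on $T$ is large, $t$ is uniform in $[T,2T]$, and $\E$ denotes expectation. `Almost always' means with probability $1-o(1)$. Implied constants may depend on $\alpha$.

For a suitable $C=C(\alpha)$, and uniformly for $\frac14\le\sigma\le6$ and $T/2\le\Im s\le3T$, one has the standard approximations \cite[Ch.\ 3]{LG}
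\begin{equation}\label{afe}
f_1(s)=\sum_{0\le n\le CT}\frac1{(n+\alpha)^{s}}+O(T^{-\sigma}),\qquad f_2(s)=\sum_{m\le CT}\frac{e(m\alpha)}{m^s}+O(T^{-\sigma}).
\end{equation}
By Montgomery and Vaughan \cite{MV}, a sum with either set of frequencies and arbitrary coefficients $a_n$ has mean square $O(\sum|a_n|^2)$. Hence, for $\sigma\le6$ and $|\tau|\le3$,
\begin{equation}\label{ms}
\E|f_j(\sigma+it+i\tau)|^2\ll
\begin{cases}(\sigma-\frac12)^{-1}&\text{if }\sigma>\frac12,\\ \log T&\text{if }\sigma\ge\frac12-2/\log T.\end{cases}
\end{equation}
The maximum of $|f_j|^2$ on a disc is at most a constant times its average on a disc larger by a fixed factor. So \eqref{ms} also bounds the mean squares of such maxima.

Finally, set
\[
\ell=\log\log T,\qquad\Lambda=\exp\{(\log\ell)^2\},\qquad\delta^+=\Lambda^{-30},\qquad\delta^-=\Lambda^{30}/\log T.
\]
Thus $\Lambda$ grows faster than any power of $\ell$ and slower than any power of $\log T$, while every power of $\log\Lambda$ is $o(\sqrt\ell)$. With $\sigma=\frac12+\delta$, the main contribution to $\theta_j$ comes from $\delta^-\le\delta\le\delta^+$.

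\section{Bounding the argument at the two ends}

In this section $f$ is either $f_1$ or $f_2$.

\begin{Lem}\label{far}
The change in $\arg f(\frac12+\delta+it)$ between $\delta=\frac52$ and $\delta=\delta^+$ has mean modulus $O((\log\Lambda)^2)$.
\end{Lem}
\begin{proof}
Apply Littlewood's lemma \cite[\S9.9]{Titchmarsh} to $[\frac12+\delta,3]\times[T,2T]$. The argument is $O(T)$ on the horizontal sides, by Lemma \ref{back}, and $|f|\gg1$ on the right side. Therefore $\E\log|f(\frac12+\delta+it)|\ge-O(1)$. Together with \eqref{ms} this gives
\[
\E\big|\log|f(\tfrac12+\delta+it)|\big|\ll\log\Lambda\qquad(\delta^+\le\delta\le\tfrac52).
\]
Divide the range into $O(\log\Lambda)$ pieces $[\delta',\delta]$ with $\delta'\ge\delta/2$. On each use Lemma \ref{back} with $s_0=\frac12+\delta+it$ and $R=\frac34\delta$. Each piece contributes $O(\log\Lambda)$ on average.
\end{proof}

Near the critical line the same reasoning would cost $O(\ell)$ for each piece, which is too much. Instead, a lower bound for $|f|$ at $\delta^-$ is carried inwards.

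\begin{Lem}\label{near}
Suppose that almost always
\begin{equation}\label{low}
|f(\tfrac12+\delta^-+it)|\ge\Lambda^{-16}\sqrt{\log T}.
\end{equation}
Then the change in $\arg f(\frac12+\delta+it)$ between $\delta=\delta^-$ and $\delta=0$ is almost always $O((\log\Lambda)^4)$.
\end{Lem}
\begin{proof}
The function $\phi=\log(\sqrt{\log T}/|f|)$ is superharmonic. Let $\phi_+$ and $\phi_-$ be its positive and negative parts. By \eqref{ms}, $\E\phi_-\ll1$ at all points considered below.

Put $\delta_k=2^{-k}\delta^-$ and $s_k=\frac12+\delta_k+it$. Let $k_1\ll\log\Lambda$ be the least $k$ with $\delta_k\le1/\log T$. Apply Lemma \ref{back} at $s_k$, with $(r,R)=(\frac12\delta_k,\frac34\delta_k)$ for $k<k_1$ and $(r,R)=(\delta_k,2\delta_k)$ for $k=k_1$. If $M_k$ are the corresponding maxima, the change of argument is
\[
\ll\sum_{k=0}^{k_1}\Big(1+\log^+\frac{M_k}{\sqrt{\log T}}\Big)+\phi_+(s_0)+\Sigma(t),\qquad\text{where }\Sigma(t)=\sum_{k=1}^{k_1}\phi_+(s_k).
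\]
The first sum has mean $O(\log\Lambda)$, and $\phi_+(s_0)\ll\log\Lambda$ when \eqref{low} holds.

For $k\ge1$ take the square centred at $s_0$ whose left side lies on $\sigma=\frac12+\delta_k$. Let $\nu_k$ be harmonic measure on its boundary, seen from $s_0$. Superharmonicity gives
\[
\int\phi_+\,d\nu_k\le\phi(s_0)+\int\phi_-\,d\nu_k.
\]
On the middle half of the left side, $\nu_k$ has density $\gg1/\delta^-$. Summing over $k$ and using Markov's inequality, one finds that almost always
\[
\frac1{\delta^-}\int_{|t'-t|\le\delta^-/4}\Sigma(t')\,dt'\le(\log\Lambda)^3.
\]
Cut $[T,2T]$ into intervals of length $\delta^-/4$. All but a proportion $o(1)$ of them contain such a $t$. In each of these, $\Sigma\le(\log\Lambda)^4$ outside a subset of relative measure $O(1/\log\Lambda)$.
\end{proof}

\section{Preliminary results}\label{prelim}

This section compares $f_1$ and $f_2$ with Gaussian functions in the range $\delta^-\le\delta\le\delta^+$. Put
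\begin{gather*}
K=2\lfloor\Lambda/2\rfloor,\qquad x=T^{1/\Lambda^{10}},\qquad y=\exp(\Lambda^{20}),\\
Y=\exp(\Lambda^6),\qquad Y_1=\exp(\Lambda^{12}),\qquad G=\exp(\Lambda^{18}).
\end{gather*}
A quantity is \emph{negligible} if it is $O(\exp(-c'\Lambda^6))$ for some constant $c'>0$. It remains so when multiplied by $\exp(O(\Lambda^5))$.

\subsection{The choice of an algebraic number}

Condition \eqref{dio} does not prevent $\alpha$ from being extremely close to algebraic irrationals. However, at a given height only one minimal polynomial matters. By a \emph{short product} is meant a polynomial in $z$ that is a product of at most $K$ factors, each of the form $n+z$ or $m$ with integers $1\le n,m\le x$. The length of a polynomial is the sum of the moduli of its coefficients.

\begin{Lem}\label{alg}
There is a primitive irreducible $P\in\mathbb{Z}[z]$, depending on $T$, of degree $2\le d\le K$ and length $\exp(O(K\log x))$, with the following property. If $\omega$ is a root of $P$, and $A$, $B$ are short products with $A(\omega)\ne B(\omega)$, then
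\[
|\log(A(\alpha)/B(\alpha))|\ge T^{-1/2}.
\]
\end{Lem}
\begin{proof}
This is the resultant argument of Gelfond. Let $H=2(x+1)^K$. Let $\mathcal S$ be the set of non-zero $R\in\mathbb{Z}[z]$ of degree at most $K$ and length at most $H$ such that $|R(\alpha)|\le T^{-1/3}$. If $\mathcal S$ is empty take $P=z^2-2$.

Otherwise each $R\in\mathcal S$ has a primitive irreducible factor $P$ with $|P(\alpha)|\le T^{-1/(3K)}$, and its length is at most $2^KH$. Suppose that two such factors $P$, $P_1$ are coprime. Column operations turn the last column of their Sylvester determinant into one with entries $\alpha^iP(\alpha)$ and $\alpha^iP_1(\alpha)$. Hence
\[
1\le|\operatorname{Res}(P,P_1)|\le2K(2^KH)^{2K}T^{-1/(3K)}.
\]
This is false, since $K^2\log x\le\Lambda^{-8}\log T$. So a single $P$ divides every member of $\mathcal S$, and \eqref{dio} shows that it is not linear.

If $A(\omega)\ne B(\omega)$ then $A-B$ is non-zero and is not in $\mathcal S$. Thus $|A(\alpha)-B(\alpha)|>T^{-1/3}$, while $0<A(\alpha),B(\alpha)\le H\le T^{1/6}$.
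\end{proof}

Fix $P$ and $\omega$. Call a positive integer $n$ \emph{good} if $P(-n)$ has a prime factor exceeding $Y$, and has at most $\Lambda^3$ distinct prime factors $p\le n$.

\begin{Lem}\label{good}
If $y\le N\le x$ then all but $O(N/\Lambda)$ of the integers in $(N,2N]$ are good.
\end{Lem}
\begin{proof}
Since $P$ has at most $d$ roots modulo any prime, the average number of primes $p\le2N$ dividing $P(-n)$ is $O(d\ell)$. This deals with the second condition.

The first follows from Chebyshev's argument. If $\omega_1,\ldots,\omega_d$ are the roots of $P$ in $\overline{\mathbb{Q}}_p$, then Gauss's lemma gives
\[
v_p(P(-n))=\sum_i\max\{0,v_p(n+\omega_i)\}.
\]
For each $p\le Y$ and each $i$, discard an integer $n_{p,i}\in(N,2N]$ that maximises $v_p(n+\omega_i)$. Discard also the $O(d\sqrt N)$ integers with $|P(-n)|\le\sqrt N$. For the remaining $n$ one has $v_p(n+\omega_i)\le v_p(n-n_{p,i})$, whence
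\[
\sum_n\sum_{p\le Y}v_p(P(-n))\log p\ll dN\log Y.
\]
So only $O(dN\log Y/\log N)$ of them can fail the first condition.
\end{proof}

Let $\mathcal N_1$ be the set of good integers in $(y,x]$, and $\mathcal N_2$ the set of all integers in $(y,x]$. To count multiplicative relations it is convenient to take a Haar-distributed character $X$ of the discrete group $\mathbb{Q}(\omega)^\times$. Then $\E X(\xi)$ is $1$ if $\xi=1$ and is $0$ otherwise. Put
\[
U_1=\sum_{n\in\mathcal N_1}\frac{X(n+\omega)}{\sqrt n},\qquad U_2=\sum_{m\le x}\frac{X(m)}{\sqrt m}.
\]
Let $D(h)$ be the number of ordered factorisations of $h$ into $K^2+1$ factors. It is submultiplicative, and
\begin{equation}\label{div}
\sum_{p\mid h\Rightarrow p\le x}\frac{D(h)}h=\prod_{p\le x}\Big(1-\frac1p\Big)^{-K^2-1}\le\exp(\Lambda^3).
\end{equation}

\begin{Lem}\label{crude}
Any product of at most $K$ factors chosen from $U_1$, $U_2$ and their conjugates has mean square at most $\exp(\Lambda^5)$.
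\end{Lem}
\begin{proof}
By H\"older's inequality it is enough to bound $\E|U_j|^{2K}$. For $U_2$ use \eqref{div}, since the square of the $K$-fold divisor function is at most $D$.

For $U_1$, Cauchy's inequality gives $\E|U_1|^{2K}\le\mu(\log T)^K$. Here $\mu$ is the greatest number of tuples in $\mathcal N_1^K$ that share a value of $\prod(n_i+\omega)$. On taking norms, such tuples share the non-zero integer $Q=\prod P(-n_i)$. As $\log|Q|\ll K^2\log x$, at most $\log T$ prime powers divide $Q$.

If $P(-n_i)$ has a prime factor $p>n_i$, then $n_i$ is determined by $p$ and a root of $P$ modulo $p$. This leaves at most $d\log T$ possibilities. Otherwise $|P(-n_i)|$ is a product of at most $\Lambda^3$ prime powers dividing $Q$, which leaves at most $2d(1+\log T)^{\Lambda^3}$ possibilities. Hence $\mu\le\exp(O(\Lambda^4\ell))$.
\end{proof}

\subsection{The moments}

Define the weights $w_{1,\delta}(n)=\sqrt{2\delta}\,(n+\alpha)^{-1/2-\delta}$ and $w_{2,\delta}(m)=\sqrt{2\delta}\,m^{-1/2-\delta}$, and put
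\[
V_1(\delta)=\sum_{n\in\mathcal N_1}w_{1,\delta}(n)(n+\alpha)^{-it},\qquad V_2(\delta)=\sum_{m\in\mathcal N_2}w_{2,\delta}(m)e(m\alpha)m^{-it}.
\]
Their Gaussian counterparts are built from independent complex Brownian motions $B_1$, $B_2$, normalised by $\E|B_j(1)|^2=1$:
\[
\widetilde V_j(\delta)=\sum_{n\in\mathcal N_j}w_{j,\delta}(n)\{B_j(n+1)-B_j(n)\},\qquad\mathcal Z_j(z)=\int_1^\infty v^{-1/2-z}\,dB_j(v).
\]
The function $\mathcal Z_j$ is holomorphic in $\Re z>0$, and $\E\,\mathcal Z_j(z)\overline{\mathcal Z_j(z')}=1/(z+\overline{z'})$.

Let $\delta^-\le\delta\le\delta^+$. The terms with $n\le y$, those with $n>x$, and by Lemma \ref{good} those in $(y,x]$ that are not good, contribute $O(1/\Lambda)$ to $\sum w_{j,\delta}(n)^2$. By \eqref{afe} and the mean value theorem quoted after it, and by the isometry of the Wiener integral,
\begin{equation}\label{close}
\E\big|\sqrt{2\delta}f_j(\tfrac12+\delta+it)-V_j(\delta)\big|^2+\E\big|\sqrt{2\delta}\mathcal Z_j(\delta)-\widetilde V_j(\delta)\big|^2\ll\Lambda^{-1}.
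\end{equation}

\begin{Lem}\label{mom}
Consider a product of at most $K$ factors $V_j(\delta)$ or $\overline{V_j(\delta)}$, in which $j\in\{1,2\}$ and $\delta\in[\delta^-,\delta^+]$ may vary from factor to factor. Its expectation changes negligibly when every $V_j$ is replaced by $\widetilde V_j$.
\end{Lem}
\begin{proof}
Expand the product. Write $n_i$, $m_i$ for the variables in the factors $V_1$, $V_2$, and $n_i'$, $m_i'$ for those in the conjugated factors. Each term is a multiple of $(A(\alpha)/B(\alpha))^{-it}$, where
\[
A(z)=\prod(n_i+z)\prod m_i,\qquad B(z)=\prod(n_i'+z)\prod m_i'.
\]
Its coefficient is bounded by its \emph{weight}, by which is meant the product of all the variables raised to the power $-\frac12$. By Lemma \ref{alg} the terms with $A(\omega)\ne B(\omega)$ contribute $O(x^KT^{-1/2})$. Suppose henceforth that $A(\omega)=B(\omega)$.

\emph{Step 1: the variables $n$ pair off.} Suppose that the $n_i'$ are not a rearrangement of the $n_i$. Cancel the common factors $n+z$, leaving $A_0$ and $B_0$. By symmetry one may assume that a factor $n+z$ remains in $A_0$. Now $P$ divides $A_0-B_0$ in $\mathbb{Z}[z]$. Putting $z=-n$, as in \cite{HSW}, shows that $P(-n)$ divides $B_0(-n)$. Hence the largest prime factor $p(n)>Y$ of $P(-n)$ divides either some $m'$, or some $n'-n$ with $n'\ne n$.

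There are at most $K^2$ choices for the positions of these two variables. For each choice the total weight is at most $\E(W\Pi)$, where $\Pi$ is a product as in Lemma \ref{crude} and $W$ is one of
\[
\sum_{\substack{n\in\mathcal N_1,\ m'\in\mathcal N_2\\p(n)\mid m'}}\frac1{\sqrt{nm'}}X\Big(\frac{n+\omega}{m'}\Big),\qquad
\sum_{\substack{n,n'\in\mathcal N_1,\ n\ne n'\\p(n)\mid n'-n}}\frac1{\sqrt{nn'}}X\Big(\frac{n+\omega}{n'+\omega}\Big).
\]
In either sum the arguments of $X$ are distinct, because $\omega\notin\mathbb{Q}$. For instance, $(a+\omega)(b+\omega)=(a'+\omega)(b'+\omega)$ forces $a+b=a'+b'$ and $ab=a'b'$. A residue class modulo $p$ has $\sum_{y<n\le x}1/n\ll1/y+(\log T)/p$. Therefore $\E|W|^2\ll(\log T)^2/Y$, and these terms are negligible by Cauchy's inequality.

In the remaining terms $A=B$. Their sum factorises as $\mathcal M_1\mathcal M_2$, where $\mathcal M_1$ runs over tuples in which the $n_i'$ rearrange the $n_i$, and $\mathcal M_2$ runs over solutions in $\mathcal N_2$ of
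\begin{equation}\label{eq}
m_1\cdots m_k=m_1'\cdots m_l'.
\end{equation}
Both are at most $\exp(\Lambda^5)$ in modulus, by Lemma \ref{crude}. By Wick's formula, $\mathcal M_1$ differs from the corresponding moment of $\widetilde V_1$ only through tuples in which two of the $n_i$ coincide. These contribute $O(K^2K!(\log T)^K/y)$. It remains to treat $\mathcal M_2$. This is trivial if $kl=0$, so let $k,l\ge1$.

\emph{Step 2: extracting a free variable.} Call an integer \emph{smooth} if all its prime factors are at most $Y$, and \emph{rough} if all exceed $Y$. Call $h$ \emph{regular} if its rough part is squarefree and its smooth part is at most $Y_1$. One has
\[
\sum_{p>Y}\frac{D(p^2)}{p^2}\ll\frac{K^4}Y,
\]
and Rankin's trick, with exponent $1/\log Y$, gives
\begin{equation}\label{rankin}
\sum_{\substack{q>Y_1\\q\text{ smooth}}}\frac{D(q)}q\le\exp(-\Lambda^6)(\log Y)^{O(K^2)}.
\end{equation}
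So irregular $h$ contribute negligibly to \eqref{div}. At most $D(h)$ solutions of \eqref{eq} have common product $h$, and each has weight $1/h$. One may therefore keep only solutions with regular product.

In such a solution the rough part of $m_1$ exceeds $y/Y_1>G^K$. Hence there is a least index $\nu$ for which the rough part $g$ of $\gcd(m_1,m_\nu')$ exceeds $G$. Write $m_1=ga$ and $m_\nu'=gb$. The \emph{reduced tuple}, in which $a$ and $b$ replace $m_1$ and $m_\nu'$, satisfies the following conditions, none of which involves $g$:
\begin{itemize}
\item[(i)] the products on its two sides equal the same regular number $h_0$;
\item[(ii)] $\gcd(a,b)$ is smooth, and hence at most $Y_1$;
\item[(iii)] the rough part of $\gcd(a,m_i')$ is at most $G$ for $i<\nu$.
\end{itemize}

Conversely, take a tuple satisfying (i)--(iii) and a rough $g>G$ with $ga,gb\in\mathcal N_2$. If $gh_0$ is regular, then $g$ is coprime to $h_0$, and one recovers a solution with exactly this $\nu$ and this $g$. For each $\nu$, at most $D(h)$ choices of the tuple and of $g$ have $gh_0=h$. So the choices with $gh_0$ irregular may be added at negligible cost.

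Thus $\mathcal M_2$ is, up to a negligible error, a sum over $\nu$ and over reduced tuples. Each tuple has a coefficient of modulus at most $1/h_0$, multiplied by
\begin{equation}\label{inner}
\sum_{\substack{g\in I\\g\text{ rough}}}\frac{e(g(a-b)\alpha)}{g^{1+\delta_1+\delta_\nu'}}.
\end{equation}
Here $I\subset(G,x]$ is an interval depending on $a$ and $b$, and $\delta_1$, $\delta_\nu'$ are the parameters attached to $m_1$, $m_\nu'$.

\emph{Step 3: the terms with $a\ne b$.} Detect roughness by $\sum\mu(q)$, taken over smooth divisors $q$ of $g$, where $\mu$ is now the M\"obius function. The $q>Y_1$ contribute negligibly, by \eqref{rankin}. By partial summation each $q\le Y_1$ contributes $O(G^{-1}\|q(a-b)\alpha\|^{-1})$ to \eqref{inner}. In view of \eqref{div} the total is negligible, except possibly for pairs $(a,b)$ such that
\[
\|q(a-b)\alpha\|<G^{-1/2}\quad\text{for some }q\le Y_1.
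\]
Let $\mathcal E$ be the set of these pairs with $a\ne b$, $a,b\le x$ and $\gcd(a,b)\le Y_1$.

For fixed $q\le Y_1$, the integers $r$ with $\|qr\alpha\|<G^{-1/2}$ include $0$, and by \eqref{dio} they are at least $G^{1/(3\kappa)}$ apart. Since $ab\ge|a-b|\min(a,b)$, it follows that
\[
\sum_{\mathcal E}\frac1{ab}\ll Y_1G^{-1/(3\kappa)}(\log T)^2.
\]
Each ratio $a/b$ occurs at most $Y_1$ times in $\mathcal E$. So $\sum_{\mathcal E}(ab)^{-1/2}X(a/b)$ has negligible mean square. Cauchy's inequality and Lemma \ref{crude} now show, as in Step 1, that the reduced tuples with $(a,b)\in\mathcal E$ have negligible total weight. For them the trivial bound $O(\log T)$ for \eqref{inner} suffices.

\emph{Step 4: the terms with $a=b$.} These come from solutions with $m_1=m_\nu'$. Every such solution with regular product does arise with this $\nu$, because the rough part of $m_1$ is then coprime to the other $m_i'$. Restoring the irregular solutions gives, with negligible error,
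\[
\mathcal M_2=\sum_{\nu=1}^l\Big(\sum_{m\in\mathcal N_2}w_{2,\delta_1}(m)w_{2,\delta_\nu'}(m)\Big)\mathcal M_2^{(\nu)},
\]
where $\mathcal M_2^{(\nu)}$ is the sum with $m_1$ and $m_\nu'$ omitted. This is Wick's recursion for the moments of $\widetilde V_2$. The bracketed sums are at most $1$, so iteration multiplies the error by $O(K!)$. Since $\widetilde V_1$ and $\widetilde V_2$ are independent, the lemma follows.
\end{proof}

\subsection{From moments to distributions}

Let $L=\log(\delta^+/\delta^-)$, so that $L<\ell$ and $L\sim\ell$. For $0\le u\le L$ and $\delta=\delta^+e^{-u}$ put
\[
g_j(u)=\sqrt{2\delta}\,f_j(\tfrac12+\delta+it),\qquad Z_j(u)=\sqrt{2\delta}\,\mathcal Z_j(\delta).
\]
Divide $[0,L]$ into $\lceil\ell^5\rceil$ equal parts by points $u_0=0,u_1,\ldots$. Let $\mathbf g$ and $\mathbf Z$ be the vectors of all the values $g_j(u_i)$ and $Z_j(u_i)$. They lie in a real Euclidean space of dimension $J\ll\ell^5$.

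\begin{Lem}\label{law}
If $|\Phi|\le1$ and $\Phi$ has Lipschitz constant $O(\ell^{10})$, then $\E\Phi(\mathbf g)=\E\Phi(\mathbf Z)+o(1)$.
\end{Lem}
\begin{proof}
By \eqref{close} one may replace $\mathbf g$ and $\mathbf Z$ by the corresponding vectors $\mathbf V$ and $\widetilde{\mathbf V}$. These have mean square $O(J)$, so $\Phi$ may be assumed to vanish outside the ball of radius $\Lambda$.

Let $\Omega=\Lambda^{1/4}$ and $\xi\in[-4\Omega,4\Omega]^J$. Since $\xi\cdot\widetilde{\mathbf V}$ is Gaussian,
\[
\frac{\E(\xi\cdot\widetilde{\mathbf V})^K}{K!}\le\Big(\frac{O(J\Omega)}{\sqrt K}\Big)^K\le e^{-K}.
\]
By Lemma \ref{mom} the moments of $\xi\cdot\mathbf V$ and $\xi\cdot\widetilde{\mathbf V}$ up to order $K$ differ negligibly. As $K$ is even, Taylor's theorem shows that the two characteristic functions differ by $O(e^{-K})$ at $\xi$.

Add to every coordinate an independent variable with density proportional to $(v^{-1}\sin\Omega v)^4$. This changes each expectation by $O(\ell^{10}J/\Omega)=o(1)$. The new characteristic functions vanish outside the cube above. By Fourier inversion the new expectations differ by $\ll(16\Lambda\Omega)^Je^{-K}=o(1)$.
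\end{proof}

\section{Computation of the limit}\label{comp}

The processes $Z_1$ and $Z_2$ are independent and stationary, with covariance
\[
\E Z_j(u)\overline{Z_j(0)}=\rho(u)=\operatorname{sech}(u/2).
\]
They are smooth, and almost surely have no zero on $[0,L]$. The next lemma is a case of the results of \cite{BF}. Their argument is given briefly, since the constant is needed.

\begin{Lem}\label{wind}
Let $\Theta_j$ be the change in $\arg Z_j$ over $[0,L]$. As $L\to\infty$, $\Theta_j/\sqrt L$ tends in distribution to a standard normal variable.
\end{Lem}
\begin{proof}
Omit the suffix $j$. By the Cauchy--Riemann equations, $\Theta$ is almost surely the derivative at $\tau=0$ of
\begin{equation}\label{logint}
\int_{\delta^-}^{\delta^+}\log\big|\sqrt{2\delta}\,\mathcal Z(\delta+i\tau)\big|\,d\delta.
\end{equation}
Let $\mathcal L_q$ be the Laguerre polynomials. A standard complex Gaussian $z$ satisfies
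\[
\log|z|=\E\log|z|-\sum_{q\ge1}\frac{\mathcal L_q(|z|^2)}{2q}
\]
in mean square. If $z$ and $z'$ have correlation $r$, then $\E\,\mathcal L_q(|z|^2)\mathcal L_{q'}(|z'|^2)$ is $|r|^{2q}$ when $q=q'$ and is zero otherwise. For the points $\delta+i\tau$ and $\delta'+i\tau'$,
\[
|r|^2=\frac{4\delta\delta'}{(\delta+\delta')^2+(\tau-\tau')^2}.
\]

Thus \eqref{logint} is a sum of mutually orthogonal processes, each stationary in $\tau$. The derivative of the $q$th at $\tau=0$ is $\int_0^L\eta_q(u)\,du$, where
\[
\eta_q=-q^{-1}\mathcal L_q'(|Z|^2)\,\Im(Z'\overline Z).
\]
To find its covariance, differentiate $|r|^{2q}/(4q^2)$ in $\tau$ and $\tau'$ at $0$, and multiply by $\delta\delta'$. The result is
\[
\E\,\eta_q(u)\eta_q(0)=\frac{\rho(u)^{2q+2}}{8q}.
\]
The substitution $v=\tanh(u/2)$ gives
\begin{equation}\label{one}
\sum_{q\ge1}\int_{-\infty}^\infty\frac{\rho(u)^{2q+2}}{8q}\,du=-\frac14\int_{-1}^1\log(v^2)\,dv=1.
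\end{equation}
So the derivatives have summable variances. By stationarity these variances also bound those of the difference quotients. Hence one may differentiate term by term in mean square, and $\Theta=\sum_q\int_0^L\eta_q(u)\,du$.

Any finite sum of the $\eta_q$ is a centred polynomial in a stationary Gaussian vector process with exponentially decaying covariances. By the diagram formula each cumulant of its integral over $[0,L]$ is $O(L)$. After division by $\sqrt L$ the integral is therefore asymptotically normal, with variance the corresponding partial sum of \eqref{one}. The omitted terms have variance at most $L$ times the tail of \eqref{one}. The lemma follows.
\end{proof}

The pieces can now be assembled.

\begin{theorem}\label{T2}
Let $\alpha\in(0,1)$ satisfy \eqref{dio}. Then $(\theta_1(t),\theta_2(t))/\sqrt{\log\log T}$ tends in distribution to a pair of independent standard normal variables. In particular, if the argument is continued horizontally from its principal value at $3+it$, then
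\[
\frac{\arg\zeta(\frac12+it,\alpha)}{\sqrt{\log\log T}}
\]
is asymptotically standard normal.
\end{theorem}
\begin{proof}
By \eqref{ms} and Cauchy's integral formula, $\E|g_j'(u)|^2+\E|g_j''(u)|^2\ll1$. Since
\[
\max_{[0,L]}|g_j'|^2\ll\int_0^L\big(|g_j'|^2+|g_j''|^2\big)\,du,
\]
almost always $\max|g_j'|\le\ell$. In that case $g_j$ varies by at most $\ell^{-3}$ on each $[u_i,u_{i+1}]$. The same holds for $Z_j$. Moreover, the probability that some $|Z_j(u_i)|$ is less than $8\ell^{-3}$ is $O(\ell^5\cdot\ell^{-6})$.

For a vector $\mathbf z=(z_{j,i})$ choose a cut-off $\psi(\mathbf z)\in[0,1]$ with Lipschitz constant $O(\ell^3)$, as follows. It equals $1$ if all $|z_{j,i}|\ge8\ell^{-3}$ and all $|z_{j,i+1}-z_{j,i}|\le\ell^{-3}$. It vanishes unless these inequalities hold with $4\ell^{-3}$ and $2\ell^{-3}$ respectively. On its support put
\[
\mathcal A_j(\mathbf z)=\sum_i\operatorname{Arg}(z_{j,i+1}/z_{j,i}).
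\]
For fixed real $\xi_1$, $\xi_2$, Lemma \ref{law} applies to
\[
\Phi=\psi\,\exp\{i(\xi_1\mathcal A_1+\xi_2\mathcal A_2)/\sqrt\ell\}.
\]

Almost always $\psi(\mathbf Z)=1$ and $\mathcal A_j(\mathbf Z)=\Theta_j$. Taking $\xi_1=\xi_2=0$ gives $\E\psi(\mathbf g)\to1$. So almost always all $|g_j(u_i)|\ge4\ell^{-3}$, and $\mathcal A_j(\mathbf g)$ is exactly the change in $\arg f_j$ from $\delta^+$ to $\delta^-$. For general $\xi_1$, $\xi_2$, Lemma \ref{wind} gives
\[
\E\exp\{i(\xi_1\mathcal A_1(\mathbf g)+\xi_2\mathcal A_2(\mathbf g))/\sqrt\ell\}\to\exp\{-\tfrac12(\xi_1^2+\xi_2^2)\}.
\]

Finally, $|g_j(L)|\ge4\ell^{-3}$ implies \eqref{low}. By Lemmas \ref{far} and \ref{near}, almost always
\[
\theta_j(t)=\mathcal A_j(\mathbf g)+O((\log\Lambda)^4),
\]
and the error is $o(\sqrt\ell)$.
\end{proof}

By Theorem \ref{T2} the sum $\theta_1+\theta_2$ is asymptotically normal with variance $2\log\log T$. Substituting this in \eqref{split} proves Theorem \ref{T1}.

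Table \ref{tab} compares the result with Selberg's. For $\zeta(s)$ the functional equation makes the two halves of the horizontal segment contribute equally. For irrational $\alpha$ each half has twice the variance, but the halves are independent. The two effects cancel exactly.

\begin{table}[h]
\caption{Variances of the limit laws, in units of $\log\log T$}
\label{tab}
\centering
\begin{tabular}{l c c c c}
\hline\hline
 & $\theta_1$ & $\theta_2$ & $\theta_1+\theta_2$ & correlation of $\theta_1,\theta_2$\\ \hline
$\alpha=1$ (Selberg) & $1/2$ & $1/2$ & $2$ & $1$\\
$\alpha$ as in \eqref{dio} & $1$ & $1$ & $2$ & $0$\\ \hline\hline
\end{tabular}
\end{table}

\section{Conclusion}

Condition \eqref{dio} was used twice: to make $\omega$ irrational in Lemma \ref{alg}, and in Step 3 of Lemma \ref{mom}. Nothing has been proved here for Liouville numbers. If $\alpha$ is extraordinarily close to a fraction with small denominator, then $f_2$ resembles a combination of Dirichlet $L$-functions over a long stretch of $u$, even when $f_1$ does not. I therefore expect that Theorem \ref{T1} fails for some such $\alpha$. It would be of interest to find the exact Diophantine threshold, and also to decide whether the moments of $S(t,\alpha)$ converge to those of the limit law.

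\end{document}
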